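\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,paralist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\SL{\mathrm{SL}}

\title{Simple polytopes that expand in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $d\ge6$ there are arbitrarily large simple $d$-polytopes, with facets of bounded size, for which all Hodge Laplacians of the boundary complex have a uniform spectral gap. In this sense not only the graph, but every layer of the face lattice is an expander. For $d=4$ no such family exists.

The polytopes arise from the polar of a cyclic polytope by repeatedly splitting and trimming ridges. The cuts follow a tower of acyclic $2$-complexes built from $\SL_3(\Z)$.
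\end{abstract}

\section{Introduction}

Let $Y$ be a finite cell complex, and let the oriented cells be an orthonormal basis of its real chain groups $C_j(Y)$. The \emph{filling constant} $\varphi_j(Y)$ is the least number such that every boundary $z\in C_j(Y)$ can be written as
\[
z=\partial c\qquad\text{with}\qquad \|c\|\le\varphi_j(Y)\,\|z\|.
\]
Thus $1/\varphi_j$ is the smallest nonzero singular value of $\partial\colon C_{j+1}\to C_j$. A bound on all $\varphi_j$ is the same as a gap above $0$ in the spectra of all \emph{Hodge Laplacians} $\Delta_j=\partial\partial^T+\partial^T\partial$. Connected graphs of bounded degree have bounded $\varphi_0$ if and only if they are expanders.

By the theorem of Lipton \& Tarjan \cite{LT}, graphs of simple $3$-polytopes have small separators, so they are far from being expanders. Kalai \cite[Conj.~20.2.12]{Kalai} conjectured a separator theorem of the same kind in each fixed dimension. Loiskekoski \& Ziegler \cite{LZ1,LZ2} refuted this with simple $4$-polytopes on $n$ vertices whose separators need $\Omega(n/\log n)$ vertices, and they asked whether the graphs can be expanders. For dual graphs of triangulated spheres, with no convexity required, Adiprasito, Lackenby, Souto \& Yashfe \cite{ALSY} showed that they can.

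All of this concerns $\varphi_0$. One might still expect that convexity, or the topology of the sphere, forces poor expansion in \emph{some} degree. This is a finite analogue of the zero-in-the-spectrum question \cite{Lott}, which Farber \& Weinberger \cite{FW} answered negatively for universal covers of closed manifolds. The known finite examples with uniform gaps are not spheres. Quotients of buildings \cite{Garland} have large top homology, and the expanding rational homology $3$-spheres of Abdurrahman et al.\ \cite{AAGLZ} and of Zung \cite{Zung} have large torsion. For the $\ell^1$-norm, Zung proved that such torsion is unavoidable in $3$-manifolds.

In this paper we show that in high dimensions even convex polytopes can expand in all degrees at once.

\begin{theorem}\label{thm:main}
For every $d\ge6$ there are a constant $C$ and simple convex $d$-polytopes $P$ with arbitrarily many vertices, such that each facet of $P$ has at most $C$ vertices and
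\[
\varphi_j(\partial P)\le C\qquad\text{for all } j.
\]
In particular, every nonzero eigenvalue of every Hodge Laplacian of $\partial P$ is at least $1/C^2$.
\end{theorem}

The same then holds for the polar simplicial polytopes, which have bounded vertex degrees. To our knowledge, the statement is new even for triangulated spheres. Some restriction on the dimension is needed: Lipton--Tarjan excludes $d=3$, and the next result leaves only $d=5$ undecided.

\begin{theorem}\label{thm:four}
For $d=4$ there is no family of polytopes as in Theorem~\ref{thm:main}.
\end{theorem}

Section~\ref{sec:construction} turns any tower of $2$-complexes into a sequence of simple polytopes. The idea of building a sphere around a tower of expanders is taken from \cite{ALSY}. Section~\ref{sec:tools} collects tools for estimating filling constants. Section~\ref{sec:tower} constructs a tower of acyclic complexes with bounded filling constants. There we adapt the method of \cite{FW} and of Higson, Roe \& Schick \cite{HRS}, who attach cells along integral approximations to a basis of the $\ell^2$-cycles. Theorems~\ref{thm:main} and~\ref{thm:four} are proved in Sections~\ref{sec:filling} and~\ref{sec:four}.

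Homology has real coefficients throughout, and $0$-cycles are understood to have coefficient sum zero.

\section{Towers of complexes and their polytopes}\label{sec:construction}

\subsection{Towers}

A \emph{tower} is a sequence $L_0,L_1,\dots$ of nonempty finite simplicial complexes of dimension at most~$2$, together with simplicial maps $\pi\colon L_{i+1}\to L_i$ that are injective on each simplex and surjective on vertices. We call a vertex $u$ a \emph{child} of $\pi(u)$, and speak of descendants and ancestors accordingly. The vertex degrees and the numbers of children are required to be bounded.

Fix a tower and a dimension $d\ge6$. ``Bounded'' will mean bounded in terms of these two data only.

\subsection{Ridges, marked points, and caps}

We construct simple $d$-polytopes $P_0\supset P_1\supset\cdots$. A facet is named by the affine function $f$ in its inequality $f\ge0$. Every inequality has an \emph{owner}, which is a vertex of some $L_l$, and $l$ is called its \emph{level}. The polytope $P_i$ is given by the inequalities of level at most $i$. At each of its points the tight inequalities will have independent linear parts. Inequalities that are nowhere tight are discarded.

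Each vertex $v$ of $L_i$ owns boundedly many inequalities. Two of them, $a_v$ and $b_v$, are distinguished, and they define a ridge $R_v=P_i\cap\{a_v=b_v=0\}$. We maintain the following properties.
\begin{compactitem}
\item[(A)] For each simplex $\sigma$ of $L_i$ there is a \emph{marked point} $x_\sigma\in P_i$ at which the tight inequalities are exactly the $a_v$ and $b_v$ with $v\in\sigma$.
\item[(B)] The owners of the facets of $P_i$ through any point of a ridge $R_v$, $v\in L_i$, form a simplex of $L_i$.
\end{compactitem}
Once $P_i$ is built, we fix \emph{caps} $U_v=\{x\in P_i: a_v(x)+b_v(x)<\eta_i\}$ for $v\in L_i$. By (B) and compactness, a small $\eta_i>0$ ensures:
\begin{compactitem}
\item[(C)] If a point lies in at least one of these caps, then the indices of the caps that contain it and the owners of the facets of $P_i$ that contain it together form a simplex of $L_i$. Every face of $P_i$ that is contained in no $R_v$ has a point outside all these caps.
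\end{compactitem}
All later inequalities will satisfy two more conditions.
\begin{compactitem}
\item[(D)] An inequality owned by a child of $v\in L_i$ is positive on $P_i\setminus U_v$.
\item[(E)] Let $\sigma$ be a simplex of $L_l$. An inequality of level greater than $l$ is negative at $x_\sigma$ if its owner descends from a vertex of $\sigma$, and positive at $x_\sigma$ otherwise.
\end{compactitem}
By (D) we have $R_u\subset U_{\pi(u)}$, so we may and do choose the caps such that $U_u\subset U_{\pi(u)}$.

Each $P_i$ is made in two steps. The first produces a simple polytope $P_i'$ with property (A), and the second achieves (B).

\subsection{Splitting the ridges}

Number the vertices of $L_0$ by $1,\dots,r$, and let $P_0'$ be the polar of a cyclic $d$-polytope with $\max\{2r,d+1\}$ vertices. Let $a_v$ and $b_v$ be its facets number $2v-1$ and $2v$. Any remaining facets get an arbitrary owner in $L_0$. As $d\ge6$, any three of these pairs together form a face of the cyclic polytope, by Gale's evenness condition \cite[Thm.~0.7]{Ziegler}. Relative interior points of the corresponding faces of $P_0'$ give (A).

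Now let $P_i$ be given. For a vertex $v\in L_i$ with children $u_1,\dots,u_q$, add the inequalities
\[
g_t=a_v+t^2b_v-2t\varepsilon\ \ge\ 0\qquad(t=1,\dots,2q),
\]
and put $a_{u_k}=g_{2k-1}$ and $b_{u_k}=g_{2k}$. Doing this for all $v$ yields $P_{i+1}'$.

For small $\varepsilon>0$ the new inequalities satisfy (D). They also satisfy (E). Indeed, at an old marked point either $a_v=b_v=0$, so that $g_t<0$, or $a_v$ and $b_v$ have the same strict sign, which $g_t$ inherits.

To get (A), note that
\[
(a_v,b_v)=\frac{2\varepsilon}{2s+1}\big(s(s+1),\,1\big)
\qquad\text{implies}\qquad g_t=b_v\,(t-s)(t-s-1).
\]
For $s=2k-1$, exactly $a_{u_k}$ and $b_{u_k}$ vanish here, while $a_v$, $b_v$ and the other $g_t$ are positive. Let $\tau$ be a simplex of $L_{i+1}$, which maps bijectively to $\sigma=\pi(\tau)$. Near $x_\sigma$ the values of the $a_v,b_v$ with $v\in\sigma$ can be prescribed independently, and all inequalities other than these and their $g_t$ are strict. Hence there is a suitable point $x_\tau$ near $x_\sigma$.

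A small generic change of the new constant terms preserves all of this and makes $P_{i+1}'$ simple.

\subsection{Then trimming the ridges}

Let $P_i'$ be given, and write $R_v'=P_i'\cap\{a_v=b_v=0\}$ for $v\in L_i$. The polytope
\[
K_v=\operatorname{conv}\{x_\sigma: v\in\sigma\in L_i\}\subset R_v'
\]
has boundedly many vertices, so it is defined in $\R^d$ by boundedly many affine inequalities $\ell\le0$. Let $K_v^\delta$ be defined by the inequalities $\ell\le\delta$. For small $\delta>0$, any facets of $P_i'$ with a common point in $K_v^\delta$ have a common point in $K_v$. They then pass through a common marked point $x_\sigma$ with $v\in\sigma$.

For each $v$ and each of its functions $\ell$ we add the inequality
\[
a_v+b_v+\varepsilon'(\delta_{v,\ell}-\ell)\ \ge\ 0,
\]
owned by $v$. Here $\varepsilon'>0$ is small and the $\delta_{v,\ell}\in(\delta/2,\delta)$ are generic. The result is the simple polytope $P_i$. The new inequalities inherit (D) and (E) from $a_v$ and $b_v$. They are strict at the marked points of level $i$, so (A) persists.

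For (B), consider a point of $R_v$. It lies in $K_v^\delta$. If a new inequality owned by $w$ is tight there, then $a_w+b_w=O(\varepsilon')$ at this point. For small $\varepsilon'$, compactness therefore gives a point of $K_v^\delta$ that lies on all these ridges $R_w'$ and on all facets of $P_i'$ through the original point. By the choice of $\delta$, all the owners involved lie in one simplex of $L_i$.

\subsection{The polar spheres}

Let $X_i$ be the nerve of the facets of $P_i$, that is, the boundary complex of the polar simplicial polytope. Let $X_i^\circ\subset X_i$ consist of the simplices that contain no pair $\{a_v,b_v\}$ with $v\in L_i$.

\begin{lemma}\label{lem:polar}
Let $i\le m$.
\begin{compactitem}
\item[\rm(i)] The vertex degrees of $X_m$ are bounded, and adjacent vertices differ in level by at most~$1$.
\item[\rm(ii)] We have $X_i^\circ\subset X_m$. Every simplex of $X_m$ on the levels $0,\dots,i$ belongs to $X_i$.
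\item[\rm(iii)] Let $l<i$, and let $Y\subset X_i$ be the subcomplex induced on the levels $l+1,\dots,i$. Sending each vertex to the ancestor in $L_l$ of its owner defines a simplicial map $Y\to L_l$, under which the preimage of every closed simplex is nonempty and acyclic.
\end{compactitem}
\end{lemma}

\begin{proof}
By (D) and the nesting of the caps, a facet owned by a proper descendant of $v$ lies in $U_v$.

(i) Suppose that two facets meet, not both of level $0$, and that one of highest level is owned by a child of $v$. By (C), the owner of the other one, or the parent of that owner, is equal or adjacent to $v$.

(ii) A simplex of $X_i^\circ$ corresponds to a face of $P_i$ that is contained in no $R_v$. By (C) this face has a point outside the caps, and by (D) no later inequality removes that point. The second claim holds because $P_m\subset P_i$.

(iii) The map is simplicial by (C). By (A) and (E), the preimage of $\sigma$ is the nerve of the facets of $P_i$ whose inequalities are violated at $x_\sigma$. There are such facets, since every vertex has a child. Their union consists of the points where rays from $x_\sigma$ first hit $P_i$. Central projection from $x_\sigma$ maps it homeomorphically onto a convex set, so the nerve is acyclic.
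\end{proof}

\section{Estimating filling constants}\label{sec:tools}

The statements in this section concern families of complexes in which each cell has boundedly many incidences. All hypotheses and conclusions are uniform over the family.

\subsection{Subdivisions and nerves}

We need quantitative versions of two standard facts.

\begin{lemma}\label{lem:nerve}
In each of the following situations $Y$ and $Y'$ have the same homology, and for each $j$ the constant $\varphi_j(Y)$ is bounded if and only if $\varphi_j(Y')$ is.
\begin{compactitem}
\item[\rm(i)] $Y$ is a polytopal complex, or a $2$-complex whose cells are attached along closed walks, and $Y'$ is its barycentric subdivision.
\item[\rm(ii)] $Y$ is a polytopal complex, and $Y'$ is the nerve of a cover of $Y$ by subcomplexes of bounded size, such that each cell lies in boundedly many of them and all nonempty intersections are acyclic.
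\end{compactitem}
\end{lemma}

\begin{proof}
Let $f$ be a chain map whose mapping cone has a differential of bounded norm. Suppose that the cone is filtered by boundedly many coordinate subcomplexes, and that the quotients are direct sums of exact complexes of bounded size with bounded integer entries. These quotients have contractions of bounded norm, which together define a map $h$ on the cone.

The chain map $u=\partial h+h\partial$ differs from the identity by a map that lowers the filtration. So $u$ has a bounded inverse, and $hu^{-1}$ is a bounded contraction of the cone. Its components give a homotopy inverse $g$ of $f$ and homotopies $gf\simeq\mathrm{id}$, $fg\simeq\mathrm{id}$, all of bounded norm. If $\mathrm{id}-gf=\partial k+k\partial$ and $z$ is a cycle with $fz=\partial c$, then $z=\partial(gc+kz)$. This and the symmetric argument compare the filling constants.

For (i), take the subdivision map, filtered by the skeleta of $Y$. For (ii), take the Mayer--Vietoris complex $\bigoplus_{S\in Y'}C_*(Y_S)$, where $Y_S$ is the intersection indexed by $S$, and its natural maps to $C_*(Y)$ and $C_*(Y')$. Filter the first cone by the skeleta of $Y$; the summands are augmented chain complexes of simplices. Filter the second by the skeleta of $Y'$; the summands are the augmented chain complexes of the $Y_S$.
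\end{proof}

\subsection{Complexes with levels}

\begin{lemma}\label{lem:levels}
Let the vertices of $Y$ be divided into levels $0,\dots,m$ of sizes $n_0,\dots,n_m$, where $n_k/n_l=O(2^{k-l})$ for $k\le l$, such that each cell lies on at most two consecutive levels. Fix $j\ge0$. Suppose that for $l\le l'\le l+2$, every cycle $z$ of dimension at most $j$ on the levels $l,\dots,l'$ bounds a chain of norm $O(\|z\|)$ on the levels $l,\dots,l'+1$. Then every $j$-cycle of $Y$ is a boundary, and $\varphi_j(Y)$ is bounded.
\end{lemma}

\begin{proof}
Write a $j$-cycle as $z=\sum_l z_l$, where $z_l$ is the part on cells whose lowest level is $l$. We find chains $u_l$ on the levels $l+1,l+2$, with $u_{-1}=u_m=0$ and $\sum\|u_l\|^2=O(\|z\|^2)$, such that each $z_l+u_{l-1}-u_l$ is a cycle. These cycles sum to $z$, and the hypothesis applies to each of them. The supports of their fillings overlap boundedly, so the claim follows.

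For $j\ge1$ consider
\[
w_l=\partial(z_0+\dots+z_l)=-\partial(z_{l+1}+\dots+z_m).
\]
This cycle lies on level $l+1$, so it is part of $\partial z_l$ and has norm $O(\|z_l\|)$. Let $u_l$ be a filling of $w_l$ given by the hypothesis.

For $j=0$ let $u_l$ be the constant chain on level $l+1$ that has the same coefficient sum as $z_0+\dots+z_l$. By Cauchy--Schwarz,
\[
\|u_l\|\le\sum_{k\le l}\sqrt{n_k/n_{l+1}}\,\|z_k\|.
\]
The coefficients decay geometrically in $l-k$, so $\sum\|u_l\|^2=O(\|z\|^2)$.
\end{proof}

\section{An acyclic tower}\label{sec:tower}

\begin{lemma}\label{lem:tower}
There is a tower of acyclic complexes $L_i$ with $\Theta(256^i)$ vertices, such that $\varphi_0(L_i)$ and $\varphi_1(L_i)$ are bounded.
\end{lemma}

The maps cannot be coverings, since each $L_i$ has Euler characteristic $1$. Instead, each $L_i$ will contain a whole sequence of Cayley graphs, which $\pi$ shifts down by one step.

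\subsection{The graphs}

The group $\Gamma=\SL_3(\Z)$ has a finite presentation $\langle S\mid R\rangle$. It has Kazhdan's property (T), so $H^1(\Gamma;\rho)=0$ for every orthogonal representation $\rho$ on a real Hilbert space \cite[Chaps.~1, 2]{BHV}.

Let $V_i$ be the disjoint union of the groups $\SL_3(\Z/2^l)$ for $0\le l\le i$, where $l=0$ contributes a single point $o$. These groups have $\Theta(256^l)$ elements, and $\Gamma$ acts transitively on each of them from the right. Let $\pi$ be reduction modulo the next lower power of $2$, with $\pi(o)=o$. It commutes with the action and is at most $256$-to-$1$.

The graph $G_i$ has vertex set $V_i$ and three types of edges. At each $x\in V_i$ it has a ``horizontal'' edge from $x$ to $xs$ for each $s\in S$, a ``vertical'' edge from $x$ to $\pi(x)$, and an ``extra'' loop. Thus $\pi$ maps $G_{i+1}$ onto $G_i$, edge by edge. With $H=\R^{V_i}$, the three types give
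\[
C_1(G_i)=H^S\oplus H\oplus H .
\]

Let $A\colon H^S\to H$ be the boundary map on horizontal edges. Let $B\colon H^R\to H^S$ send $(x,r)$ to the cycle traced by the relator $r$ from $x$. Both maps are given by matrices over $\Z\Gamma$ that do not depend on $i$. They commute with the push-forward $T$ induced by $\pi$, which has norm at most $16$. The following consequence of property (T) is known; compare~\cite{BS}.

\begin{lemma}\label{lem:T}
There is an $\varepsilon>0$ such that $A^TA+BB^T\ge\varepsilon$ for all $i$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of unit vectors $x$ with $Ax\to0$ and $B^Tx\to0$. In an ultraproduct of the representations $H$ it defines a unit vector with $Ax=0$ and $B^Tx=0$. This is a nonzero $1$-cocycle orthogonal to all coboundaries, which contradicts $H^1=0$.
\end{proof}

Hence $\ker A=\operatorname{im}B$, and the pseudoinverses $A^+$ and $B^+$ have bounded norm. In particular, a $0$-cycle on three consecutive levels of $G_i$ can be pushed along vertical edges to the lowest of these levels and filled there by $A^+$. By Lemma~\ref{lem:levels}, $G_i$ is connected and $\varphi_0(G_i)$ is bounded.

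\subsection{The 2-cells}

For $u\in H^S$ the chain $((1-T)u,Au,0)$ is a cycle. It is a combination of the \emph{squares} with corners $x$, $xs$, $\pi(x)s$, $\pi(x)$. So for $x\in H^S$ and $y\in H$ the formula
\[
D(x,y)=\big(BB^+x+(1-T)A^+y,\ \ AA^+y,\ \ Ax+y-AA^+y\big)
\]
defines a combination of relator cycles, squares, and extra loops. Let $e_o$ be the vertical loop at $o$. We claim that the map
\begin{equation}\label{eq:D}
(x,y,t)\longmapsto D(x,y)+te_o\qquad(t\in\R)
\end{equation}
is bounded below, uniformly in $i$.

Indeed, $AA^+$ is the orthogonal projection onto $\operatorname{im}A$, and the basis vector of $o$ is orthogonal to $\operatorname{im}A$. So the vertical component controls $AA^+y$ and $t$. The extra component controls $Ax$ and $y-AA^+y$. Now $y$ is controlled, so the horizontal component controls $BB^+x$. Finally, $x=BB^+x+A^+Ax$.

By Lemma~\ref{lem:T} and the Weierstrass approximation theorem, we can approximate $A^+$ by $A^Tf(AA^T)$ and $B^+$ by $B^Tf(BB^T)$, uniformly in $i$, where $f$ is a rational polynomial. Let $D'$ be obtained from $D$ by this substitution. Its values are still combinations of relator cycles, squares, and extra loops. If the approximation is close enough, then \eqref{eq:D} remains uniformly bounded below with $D'$ in place of $D$. It is then an isomorphism onto the cycle space of $G_i$, as both spaces have dimension $(|S|+1)|V_i|+1$.

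There are $|S|+1$ basis vectors of $H^S\oplus H$ at each point $v\in V_i$. The map $D'$ sends each of them to a rational combination of relator cycles, squares, and extra loops based at points $vg$. The finitely many $g\in\Gamma$ that occur and the coefficients depend neither on $v$ nor on $i$. Multiply by a common denominator $M$. We realize the resulting cycle by a closed walk: for each term in turn, go from $v$ to $vg$ along a fixed word, run around the cycle the required number of times, and go back.

Attach a $2$-cell to $G_i$ along each of these walks, and one more along $e_o$. The walks have bounded length, so each cell has boundedly many incidences. The boundary map on $2$-chains is $(x,y,t)\mapsto MD'(x,y)+te_o$. Hence the complex is acyclic, and its filling constants are bounded.

The map $\pi$ sends each walk at $v$ to the corresponding walk at $\pi(v)$, and $e_o$ to $e_o$. So it extends to the $2$-cells, mapping open cells homeomorphically. Let $L_i$ be the second barycentric subdivision, which is a simplicial complex. These complexes form a tower, and Lemma~\ref{lem:nerve}(i) completes the proof of Lemma~\ref{lem:tower}. \qed

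\section{Filling the cycles of the polytopes}\label{sec:filling}

We now apply Section~\ref{sec:construction} to the tower of Lemma~\ref{lem:tower} and check the hypothesis of Lemma~\ref{lem:levels} for $X_m$. Let $0\le j\le d-3$, and let $z$ be a $j$-cycle of $X_m$ on the levels $l,\dots,l'$, where $l'\le l+2$. Put $i=\min\{l'+1,m\}$. By Lemma~\ref{lem:polar}(ii), $z$ is a cycle of $X_i$.

\subsection{Filling in an intermediate polytope}

We first find a chain $c$ of $X_i$ on the levels $l,\dots,i$, with $\partial c=z$ and $\|c\|=O(\|z\|)$. For $l=0$ this is clear, since $X_i$ is then a $(d-1)$-sphere of bounded size.

For $l\ge1$ let $Y\subset X_i$ be induced on these levels, and consider the map $Y\to L_{l-1}$ of Lemma~\ref{lem:polar}(iii). Cover $L_{l-1}$ by its maximal simplices, and $Y$ by their preimages. The preimages have bounded size because $i-l\le3$. The two covers have the same nerve, and in both of them all nonempty intersections are acyclic. Two applications of Lemma~\ref{lem:nerve}(ii) show that $Y$ is acyclic and has bounded filling constants. This gives $c$.

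\subsection{Moving the filling off the ridges}

If $i=m$, then $c$ is already a chain of $X_m$. Otherwise $z$ uses no vertex of level $i$, so it lies in $X_i^\circ$, and we move $c$ into $X_i^\circ$ as well.

Let $Z\subset\partial P_i$ be the union of the ridges $R_v$, $v\in L_i$. By (A) and (B) their nerve is $L_i$. They have bounded size and convex intersections. So by Lemma~\ref{lem:nerve}(ii), $Z$ is acyclic and has bounded filling constants. By transposition, each cocycle of positive degree on $Z$ is the coboundary of a cochain whose norm is at most a constant times as large.

The $q$-simplices of $X_i$ outside $X_i^\circ$ correspond to the $(d-1-q)$-faces of $Z$. This gives an isometry of complexes
\[
C_q(X_i,X_i^\circ)\ \cong\ C^{d-1-q}(Z).
\]
The relative cycle $c$ corresponds to a cocycle of degree $d-2-j\ge1$. Hence there is a chain $b$, supported on simplices outside $X_i^\circ$, such that $\|b\|=O(\|c\|)$ and $c-\partial b$ lies in $X_i^\circ$. By (B), $b$ uses only vertices of level $i$. By Lemma~\ref{lem:polar}(ii), $c-\partial b$ is a chain of $X_m$. It fills $z$, lies on the levels $l,\dots,l'+1$, and has norm $O(\|z\|)$.

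\subsection{Proof of Theorem~\ref{thm:main}}

The sphere $X_m$ has $\Theta(256^l)$ vertices of level $l$. Its degrees are bounded by Lemma~\ref{lem:polar}(i), so the facets of $P_m$ have bounded size. Lemma~\ref{lem:levels} now shows that $\varphi_j(X_m)$ is bounded for $0\le j\le d-3$.

The boundary maps of $\partial P_m$ are the transposes of those of $X_m$, so
\[
\varphi_j(\partial P_m)=\varphi_{d-2-j}(X_m).
\]
This is bounded for $1\le j\le d-2$. Finally, $\partial P_m$ and $X_m$ have the same barycentric subdivision. So by Lemma~\ref{lem:nerve}(i) the bound on $\varphi_0(X_m)$ gives a bound on $\varphi_0(\partial P_m)$. \qed

\section{Dimension four}\label{sec:four}

Suppose that there is a family of simple $4$-polytopes $P$ as in Theorem~\ref{thm:main}. Their graphs are expanders, and by Lemma~\ref{lem:nerve}(i) so are their facet adjacency graphs. We show that every closed walk has a filling of linear area, and then exhibit one that does not. The role of integrality in the first step is in the spirit of \cite{Zung}. The second step is a version of the fact that expanders are not hyperbolic \cite{Benjamini}.

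\subsection{Rounding a filling}

Let $z$ be a simple cycle of length $L$ in the graph of $P$. Then $z=\partial a=\partial b$, where $a$ is an integral $2$-chain and $b$ is a real one with $\|b\|^2=O(L)$. Since $H_2(\partial P)=0$, we have $a-b=\partial\theta$ for a real function $\theta$ on the coherently oriented facets.

For adjacent facets $F,F'$ this gives $\theta(F)-\theta(F')\equiv\pm b(F\cap F')$ modulo $1$. Hence the function $g=\exp(2\pi\sqrt{-1}\,\theta)$ satisfies
\[
\sum_{F\sim F'}|g(F)-g(F')|^2=O(L).
\]
By expansion, $\sum_F|g(F)-\gamma|^2=O(L)$ for some $\gamma\in\mathbb{C}$. Moving $\gamma$ to a nearest point of the unit circle at most doubles each distance. After adding a constant to $\theta$ we may thus assume that $\gamma=1$.

Write $\theta=\theta_0+\theta'$, with $\theta_0$ integral and $|\theta'|\le\frac12$. Then $\|\theta'\|^2=O(L)$. The chain $a-\partial\theta_0=b+\partial\theta'$ fills $z$ and has squared norm $O(L)$. It is integral, so its $\ell^1$-norm is $O(L)$ as well. By decomposing into simple cycles, we get the same bound for every closed walk of length $L$.

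\subsection{A walk of quadratic area}

Let $P$ have $n$ vertices. There is a constant $h>0$ such that each set of $s\le n/2$ vertices has at least $hs$ outside neighbors. Fix a large constant $M$ and put $r=\lfloor(\log_5n)/2M\rfloor$. The graph has a shortest path of length $2Mr$. Let $x,y$ be its ends, $w$ its midpoint, and $W$ the ball of radius $r$ around $w$, so $|W|\le5^r$.

For large $M$ and $n$, the balls of radius $(M-1)r-1$ around $x$ and $y$ avoid $W$ and have at least $2|W|/h$ vertices. In the graph with $W$ deleted they keep growing by a factor of at least $1+h/2$ per step, until they have more than $n/2$ vertices. So $x$ and $y$ are joined outside $W$ by a path of length $O(\log n)=O(r)$. The two paths form a closed walk of length $O(r)$.

For an edge $e$ directed from $u$ to $v$, put
\[
\omega(e)=\max\{r-\operatorname{dist}(w,e),0\}\cdot\big(\operatorname{dist}(x,v)-\operatorname{dist}(x,u)\big).
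\]
Around a $2$-face the second factor sums to zero and the first varies by $O(1)$, so $\omega$ sums to $O(1)$. Along our closed walk it sums to at least $r^2$. Every filling of the walk therefore has $\ell^1$-norm $\Omega(r^2)$. For large $n$ this contradicts the bound $O(r)$, which proves Theorem~\ref{thm:four}. \qed

\section{Final comments}

The walk of quadratic area exists in every dimension, as soon as the graph is an expander and the $2$-faces have bounded size. So Theorem~\ref{thm:main} would be false with the $\ell^1$-norm in place of the Euclidean norm.

We do not know what happens for $d=5$. The assumption $d\ge6$ was used only to place the $2$-complex $L_0$ in a cyclic polytope, with each vertex replaced by an edge. For $d=5$, the rounding argument of Section~\ref{sec:four} applies to $2$-cycles rather than to closed walks, and we do not obtain a contradiction from it.

\end{document}
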